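\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\se}{\widehat{\mathrm{se}}}
\newcommand{\hV}{\widehat V}
\newcommand{\hW}{\widehat W}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\allowdisplaybreaks

\begin{document}

\title{\Large\bf Randomization justifies cluster-robust inference without asymptotic normality in staggered rollout experiments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Design-based confidence intervals for staggered rollout cluster randomized experiments have been justified one estimator at a time, through a linearization and a central limit theorem. We give a justification for general estimators that uses neither. With $I$ clusters, the covariance of any estimator fitted separately by adoption time is at most $1+2/I$ times its expected jackknife covariance, in the L\"owner ordering. The constant is sharp, and one observable leave-two-out term extends the bound to all estimators. Our main result concerns coverage. If the standard error is stable, no cluster dominates, and the leave-two-out term is small, then the randomization distribution of the estimator is close to a $1$-Lipschitz image of a normal distribution. Every such image can occur. The usual $95\%$ interval then covers the median of the estimator with probability at least $0.95$ and its mean with probability at least $0.94999$, up to a nonasymptotic error. That error depends only on the three conditions, and not otherwise on the number of periods, the cluster sizes, the allocation or the working model.
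\end{abstract}

\section{Introduction}

In a staggered rollout cluster randomized experiment (SR-CRE), also known as a stepped wedge trial, clusters are randomized to the time at which they start treatment. These trials are analyzed with many working models, from cluster-period regressions to mixed models and machine learning. A common way to report any of them is an estimate plus or minus a multiple of a cluster-robust or jackknife standard error (Liang and Zeger, 1986; Mancl and DeRouen, 2001; Ouyang et al., 2026). We ask when the randomization alone justifies this interval.

Since Neyman (1923), the design-based answer has had two parts: a conservative variance estimator and a central limit theorem (Li and Ding, 2017). Both are worked out anew for each estimator. Examples are regression adjustment (Lin, 2013; Guo and Basse, 2023), many covariates (Lei and Ding, 2021; Lu et al., 2023), many arms (Shi and Ding, 2022), clusters (Su and Ding, 2021), and staggered adoption (Athey and Imbens, 2022; Roth and Sant'Anna, 2023). Chen and Li (2025) carried out this program for least squares estimators of dynamic effects in SR-CREs. They held the number of periods and the cluster sizes fixed, and asked what happens in other regimes. The closest result for general estimators is that of Park and Wager (2026). They used a Poincar\'e inequality to construct variance estimators that are conservative in expectation for any estimator, extending Efron and Stein (1981); see also Bloznelis and G\"otze (2001). Under two-arm complete randomization, their construction deletes treated and control units together. A guarantee in expectation does not give the coverage of a normal-quantile interval. For independent data, Hansen (2022) studied the jackknife in clustered linear regression, and Kuchibhotla et al.\ (2024) avoided the central limit theorem by using a different and longer interval.

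This article establishes both the variance guarantee and the coverage guarantee for general estimators. Theorem \ref{thm:var} bounds the variance of any estimator in terms of the ordinary jackknife or sandwich, with the best constant and for any number of arms. Theorems \ref{thm:contr} and \ref{thm:cover} are the main results. They show that the estimator is no more dispersed than a normal variable whose standard deviation is the standard error, and that the usual interval is therefore valid. The estimator need not be asymptotically linear or asymptotically normal. To our knowledge, this is the first design-based coverage theorem for this interval that needs neither property. Proposition \ref{prop:sharp} shows that the description of the possible limits is exact.

The idea comes from Gaussian isoperimetry (Sudakov and Tsirelson, 1974; Borell, 1975). A $1$-Lipschitz function of a standard normal vector of any dimension is distributed as a $1$-Lipschitz function of one standard normal variable. In an experiment, the standard error plays the part of the length of the gradient. We prove an approximate form of the inequality of Bobkov (1997) for random permutations, by a martingale argument in the spirit of Capitaine et al.\ (1997) and Barthe and Maurey (2000). The difficulty is that the assignment of one cluster cannot be changed alone, and the direct use of pair exchanges loses a constant factor. We overcome this by using the fact that the martingale increments have zero row and column sums. Discrete derivatives have been used for normal approximation by Chatterjee (2008), among others. Our conditions do not imply normality.

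Section \ref{sec:design} gives the setting. Section \ref{sec:main} states the general results, Section \ref{sec:appl} applies them to working models, and Section \ref{sec:conc} concludes. All proofs are in the Supplement that follows.

\section{Staggered rollout cluster randomized experiments}\label{sec:design}

\subsection{Assumptions and estimands}

There are $I\ge2$ clusters, $J$ periods and adoption times $\calA=\{1,\ldots,J,\infty\}$. Cluster $i$ has adoption time $A_i$, and $\calI(a)=\{i:A_i=a\}$ has prespecified size $I(a)\ge1$. Individual $n=1,\ldots,N_{ij}$ of cluster $i$ in period $j$ has potential outcomes $Y_{ijn}(a)$. Potential outcomes, covariates and cluster-period sizes are fixed.

\begin{assumption}[No interference between clusters]\label{as:1}
The observed outcome is $Y_{ijn}(A_i)$.
\end{assumption}

\begin{assumption}[Complete randomization]\label{as:2}
$\bm A=(A_1,\ldots,A_I)$ is uniformly distributed over all assignments with $|\calI(a)|=I(a)$ for every $a$.
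\end{assumption}

Anticipation, dynamic effects and informative cluster sizes are unrestricted, and $I(a)=1$ is allowed. Given nonnegative weights $\pi_{ijn}$ that sum to one in each period, let $\widetilde Y_{ij}(a)=I\sum_n\pi_{ijn}Y_{ijn}(a)$ be the scaled cluster-period total. The dynamic weighted average treatment effects (DWATEs) of Chen and Li (2025) are
\[
\tau_j(a,a')=I^{-1}\sum_{i=1}^I\{\widetilde Y_{ij}(a)-\widetilde Y_{ij}(a')\}.
\]
We write $\theta$ for a scalar estimand, such as a linear combination of DWATEs.

\subsection{Estimators and cluster scores}

An estimator $T$ is any real function of the observed data, and hence of $\bm A$. If it uses random numbers, we condition on them. For a set $U$ of clusters, $T_{-U}$ is a refit that uses neither the outcomes nor the adoption times of the clusters in $U$. It may use the covariates and sizes of all clusters, and any convention may be adopted when the refit is degenerate. In particular, $T_{-ik}=T_{-\{i,k\}}$ is unchanged when $A_i$ and $A_k$ are exchanged.

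\emph{Cluster scores} are any statistics $D_1,\ldots,D_I$. The jackknife takes $D_i=T-T_{-i}$, and a sandwich estimator takes the estimated influence of cluster $i$. Define
\begin{equation}\label{eq:VW}
\begin{gathered}
R_{ik}=1(A_i\ne A_k)\,(T-T_{-ik}-D_i-D_k),\\
\hV=\sum_iD_i^2,\qquad \se=\hV^{1/2},\qquad \hW=\frac1I\sum_{i\ne k}R_{ik}^2 .
\end{gathered}
\end{equation}
All of these are observable. The quantity $\hW$ is small relative to $\hV$ when the scores predict the effect of deleting a typical pair of clusters. This is much weaker than asymptotic linearity, because each score may depend on all the data. For a vector estimator, squares are replaced by outer products.

\section{Design-based properties of general estimators}\label{sec:main}

\subsection{Conservative variance estimation}

\begin{theorem}\label{thm:var}
Under Assumptions \ref{as:1} and \ref{as:2}, for every estimator and all cluster scores,
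\[
\{\Var(T)\}^{1/2}\le\{(1+2/I)\,\E\hV\}^{1/2}+(\E\hW)^{1/2}.
\]
Hence, for a vector estimator and every $\kappa>0$,
\[
\Cov(\bm T)\preceq(1+\kappa)(1+2/I)\,\E\hV+(1+\kappa^{-1})\,\E\hW .
\]
\end{theorem}

Theorem \ref{thm:var} has no regularity conditions. It applies with a fixed number of clusters of arbitrary sizes. The term $\hW$ cannot be omitted in general. The adoption time of one deleted cluster can be read off from the others, so a statistic such as a covariate imbalance can have refits $T_{-i}=T$ and still have positive variance.

The term vanishes for an important class. Call $\bm T$ \emph{arm-wise} if $\bm T=\sum_{a}\bm f_a\{\calI(a)\}$, where $\bm f_a(S)$ uses only the outcomes of the clusters in $S$ and the covariates and sizes of all clusters. Its refits are obtained by removing the deleted clusters from the sets $\calI(a)$.

\begin{corollary}\label{cor:arm}
Under Assumptions \ref{as:1} and \ref{as:2}, every arm-wise estimator with jackknife scores has $\hW=0$, and
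\[
\Cov(\bm T)\preceq(1+2/I)\,\E\hV .
\]
For each even $I\ge4$, equality holds for some nonconstant arm-wise estimator.
\end{corollary}

The unadjusted and fully interacted estimators of Chen and Li (2025) are arm-wise, at all three levels of aggregation, when the weights and covariate centers are held fixed in the refits. Corollary \ref{cor:arm} therefore gives a finite-sample guarantee for their whole vector of estimated DWATEs, with any number of covariates.

\subsection{The randomization distribution}

Let $\sigma>0$ be any constant, for example $(\E\hV)^{1/2}$, and define
\begin{equation}\label{eq:eps}
\eps=\frac{\{\E(\se-\sigma)^2\}^{1/2}}{\sigma}+\frac{(\E\hW)^{1/2}}{\sigma}+\frac{\sum_i\E|D_i|^3}{\sigma^3}.
\end{equation}
The first term is small when the standard error varies little across assignments. The second is the correction in Theorem \ref{thm:var}, and it is zero for arm-wise estimators with jackknife scores. The third is small when no cluster dominates. Write $\Phi$ and $\phi$ for the standard normal distribution and density functions, and let $Z\sim\mathcal N(0,1)$.

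\begin{theorem}\label{thm:contr}
For every $K>0$ there are constants $\eps_K>0$ and $C_K$, depending only on $K$, with the following property. Under Assumptions \ref{as:1} and \ref{as:2}, let $Q$ be the quantile function of $T/\sigma$. If $\eps\le\eps_K$, there is a nondecreasing $1$-Lipschitz function $f$ such that
\[
\E\bigl|Q\{\Phi(Z)\}-f(Z)\bigr|+\sup_{|z|\le K}\bigl|Q\{\Phi(z)\}-f(z)\bigr|\le C_K\,\eps^{1/10}.
\]
\end{theorem}

Since $T/\sigma$ is distributed as $Q\{\Phi(Z)\}$, Theorem \ref{thm:contr} extends Neyman's inequality from the variance to the whole distribution. Up to the error term, two quantiles of $T$ are no farther apart than the corresponding quantiles of $\mathcal N(0,\sigma^2)$. A classical central limit theorem with a conservative variance is the case of linear $f$.

\subsection{Coverage}

For $c>0$, let $s_c$ be the unique solution of $\E(Z+s)_+=c$, and put
\[
\alpha(c)=\Phi(-s_c)+\Phi(s_c-2c).
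\]

\begin{theorem}\label{thm:cover}
For every $c>0$ there is a constant $C_c$, depending only on $c$, such that under Assumptions \ref{as:1} and \ref{as:2} the following hold for every estimator, all cluster scores and every $\sigma>0$.
\begin{itemize}
\item[(a)] For every median $\mu$ of $T$,
\[
\bbP(|T-\mu|>c\,\se)\le2\Phi(-c)+C_c\,\eps^{1/10}.
\]
\item[(b)] For every estimand $\theta$,
\[
\bbP(|T-\theta|>c\,\se)\le\alpha(c)+C_c\bigl(\eps^{1/10}+|\E T-\theta|/\sigma\bigr).
\]
\end{itemize}
\end{theorem}

Numerically, $s_{1.96}\approx1.9503$, $\alpha(1.96)\approx0.050007$ and $\alpha(1.9601)<0.05$. Thus, when the bias is negligible and $\eps\to0$, the interval $T\pm1.9601\,\se$ has limiting coverage at least $95\%$. This holds along every sequence of experiments. The number of periods, the cluster sizes and the number of parameters may grow at any rate, provided $\eps\to0$, and $T$ need not have a limiting distribution.

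\begin{proposition}\label{prop:sharp}
\begin{itemize}
\item[(a)] For every $1$-Lipschitz $f$ there is a sequence of experiments, estimators and scores with $\se=\sigma=1$ and $\eps\to0$, such that $T\to f(Z)$ in distribution and $\E T\to\E f(Z)$. Consequently, $2\Phi(-c)$ and $\alpha(c)$ in Theorem \ref{thm:cover} cannot be reduced.
\item[(b)] The first term of \eqref{eq:eps} cannot be dropped. There is a sequence for which the other two terms tend to zero while $\bbP(|T-\E T|>1.96\,\se)$ tends to a limit above $0.18$.
\end{itemize}
\end{proposition}

By part (a), Theorem \ref{thm:cover} cannot be obtained from a central limit theorem. Its conditions allow limits that are skewed, bounded or have atoms.

\section{Applications and recommendations}\label{sec:appl}

\subsection{Arbitrary prediction algorithms}

The bias term in Theorem \ref{thm:cover}(b) can be removed by a known leave-one-out device (Mickey, 1959; Wu and Gagnon-Bartsch, 2018; Sanguiao Sande and Zhang, 2021). Let $\widetilde{\bm Y}_i=(\widetilde Y_{ij}(A_i))_{j\le J}$. For $S\subseteq\calI(a)$, let $\bm m_S(k)$ be the prediction of the totals of cluster $k$ by any algorithm trained on the outcomes in $S$, with $\bm m_\emptyset=\bm 0$. Define
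\begin{equation}\label{eq:mickey}
\bm\beta(S)=\frac1{I|S|}\sum_{i\in S}\Bigl[\sum_{k\in S\setminus i}\widetilde{\bm Y}_k+\sum_{k\notin S\setminus i}\bm m_{S\setminus i}(k)+(I-|S|+1)\{\widetilde{\bm Y}_i-\bm m_{S\setminus i}(i)\}\Bigr],
\end{equation}
and estimate $\tau_j(a,a')$ by $\beta_j\{\calI(a)\}-\beta_j\{\calI(a')\}$.

\begin{corollary}\label{cor:ml}
Suppose Assumptions \ref{as:1} and \ref{as:2} hold and every $I(a)\ge2$. For any prediction algorithm, the resulting vector $\widehat{\bm\tau}$ is exactly unbiased for the DWATEs, and with jackknife scores $\Cov(\widehat{\bm\tau})\preceq(1+2/I)\E\hV$. For each linear combination $\theta$ of DWATEs and its plug-in estimator $T$,
\[
\bbP(|T-\theta|>c\,\se)\le\alpha(c)+C_c\,\eps^{1/10}.
\]
\end{corollary}

The algorithm need not converge to any limit. The corollary asks only that the standard error be stable and that no cluster dominate.

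\subsection{A sufficient condition in terms of refits}

For $|S|\le1$ and distinct $i,k\notin S$, define
\[
D_{i|S}=T_{-S}-T_{-(S\cup i)},\qquad D_{ik|S}=D_{i|S}-D_{i|S\cup k},
\]
where the first formula is also used for $|S|=2$. Let $\bm D_S$ be the symmetric matrix with these entries $D_{ik|S}$ and zeros elsewhere. Throughout, $\|\cdot\|$ is the Euclidean or operator norm.

\begin{proposition}\label{prop:prim}
Use jackknife scores and $\sigma^2=\E\hV>0$. Let $\delta$ be a random variable with $|D_{i|S}|\le\delta$ and $\|\bm D_S\|\le\delta$ for all $|S|\le1$ and $i\notin S$. If $\rho=(I\,\E\delta^4)^{1/4}/\sigma\le1$, then $\eps\le C\rho$ for an absolute constant $C$.
\end{proposition}

The regular orders are $D_{i|S}=O(I^{-1})$, $D_{ik|S}=O(I^{-2})$ and $\sigma\asymp I^{-1/2}$, which give $\rho=O(I^{-1/4})$. The operator norm also allows $D_{ik|S}$ of order $I^{-3/2}$. Interactions of that size can contribute to the leading term of the variance.

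\subsection{Pooled linear working models}

Linear mixed models and linear estimating equations with fixed working covariances are not arm-wise in general. After whitening, they take the form
\[
T=\bm c^\top\widehat{\bm\beta},\qquad \widehat{\bm\beta}=\arg\min_{\bm\beta}\ \sum_i\|\bm y_i-\bm X_i\bm\beta\|^2+\bm\beta^\top\bm\Omega\bm\beta,
\]
where $(\bm y_i,\bm X_i)$ depends on the assignment only through $A_i$, and $\bm\Omega\succeq\bm0$ is fixed. The jackknife $\hV$ is then the estimator of Mancl and DeRouen (2001). Suppose that all fits with at most three clusters deleted are unique.

For a given fit, let $\bm B=(\sum_i\bm X_i^\top\bm X_i+\bm\Omega)^{-1}$, $\bm H_{ik}=\bm X_i\bm B\bm X_k^\top$ and $\bm w_i=\bm X_i\bm B\bm c$. Let $\bm e_i$ be the residual vector of cluster $i$, projected on the column space of $\bm X_i$. Over all fits with at most one cluster deleted, let $\bar w$, $\bar e$, $\bar h$ and $\chi$ be the maxima of $\|\bm w_i\|$, $\|\bm e_i\|$, $\mathrm{tr}\,\bm H_{ii}$ and $\|(\Id-\bm H_{UU})^{-1}\|$, where $U$ ranges over sets of one or two retained clusters.

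\begin{corollary}\label{cor:gls}
Proposition \ref{prop:prim} applies with $\delta=(4+2\bar h)\chi^3\,\bar w\,\bar e$. If $I\,\E\delta^4=o(\sigma^4)$, then
\[
\limsup\bbP(|T-\E T|>c\,\se)\le\alpha(c).
\]
\end{corollary}

For example, the condition holds when $\bar w=O(I^{-1})$, $\sigma\asymp I^{-1/2}$, and $\bar e$, $\bar h$ and $\chi$ are bounded. This allows the number of parameters to be proportional to $I$. The interval covers $\E T$, and whether $\E T$ is close to the intended estimand depends on the working model.

These results support reporting the leave-one-cluster-out standard error. For a pooled model, we suggest also comparing $\hW$ with $\hV$. When bias from many covariates is a concern, \eqref{eq:mickey} removes it.

\section{Concluding remarks}\label{sec:conc}

Under complete randomization, a stable cluster-robust standard error controls the whole distribution of an estimator, provided no cluster dominates and pair deletions are nearly additive. Nothing in the proofs is specific to rollouts, so the results hold for every completely randomized experiment.

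Several limitations remain. The exponent $1/10$ is not optimized and the constants $C_c$ are not explicit, so Theorem \ref{thm:cover} does not certify a particular small trial. The terms of $\eps$ are expectations over assignments, and their observed counterparts are only diagnostics. The proof shows that $\eps\ge I^{-1/2}/8$ whenever $\eps\le1/2$. With a fixed number of clusters, we therefore obtain the variance guarantee but no vanishing coverage error. Simultaneous regions with sharp constants, and covariate-constrained randomization, are left open.

\section*{Supplement}

Create $I$ slots, of which $I(a)$ carry adoption time $a$. By Assumption \ref{as:2}, the assignment can be generated by a uniformly random bijection $\omega$ from clusters to slots. For a function $g$ of $\omega$, write $g^{ik}$ for its value after $\omega(i)$ and $\omega(k)$ are exchanged. The exchange preserves the law of $\omega$. With $F_{ik}=D_i+D_k+R_{ik}$, we have
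\begin{equation}\label{eq:swap}
T-T^{ik}=F_{ik}-F_{ik}^{ik}.
\end{equation}
Indeed, if $A_i\ne A_k$ then $F_{ik}=T-T_{-ik}$, and $T_{-ik}$ is invariant under the exchange. If $A_i=A_k$, both sides vanish. The letter $C$ denotes absolute constants that may change from line to line.

\subsection*{S1\quad Proofs of Theorem \ref{thm:var} and Corollary \ref{cor:arm}}

Let $P_{ik}g=g-g^{ik}$. This operator is self-adjoint and positive semidefinite, and $P_{ik}^2=2P_{ik}$. Put
\[
L=I^{-1}\sum_{i<k}P_{ik},\qquad L_i=I^{-1}\sum_{k\ne i}P_{ik}.
\]
We first show that
\begin{equation}\label{eq:ops}
L\preceq L^2,\qquad \sum_iL_i^2\preceq(1+2/I)L^2 .
\end{equation}
The first inequality is the spectral gap of Diaconis and Shahshahani (1981). We obtain both by expanding the square of the generator, as in Boudou et al.\ (2006).

Let $O$ be the sum of $P_pP_{p'}$ over ordered couples $(p,p')$ of pairs that share exactly one cluster, and let $O'$ be the same sum over disjoint pairs. Then
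\[
I^2L^2=2IL+O+O',\qquad I^2\sum_iL_i^2=4IL+O .
\]
Operators of disjoint pairs commute, so $O'\succeq0$. For a triple $t$ of clusters, write $\Lambda_t=\sum_{p\subset t}P_p=3-G_t$, where $G_t$ is the sum of the three exchanges within $t$. Since $G_t^2/9$ is the average over the three even permutations of $t$, it is a projection. Hence $\Lambda_t$ has eigenvalues in $\{0,3,6\}$, and $\Lambda_t^2-2\Lambda_t\succeq\Lambda_t$. Summing over triples gives $O\succeq(I-2)IL$, and so $L^2\succeq L$. Also
\[
\sum_iL_i^2=L^2+2L/I-O'/I^2\preceq(1+2/I)L^2,
\]
which proves \eqref{eq:ops}.

\emph{Proof of Theorem \ref{thm:var}.} The kernel of $L$ consists of the constants, so $Lu=T-\E T$ for some $u$. Let $v=\Var(T)=\E(Lu)^2$. The function $P_{ik}u$ changes sign under the exchange of $i$ and $k$, so \eqref{eq:swap} gives $\E(TP_{ik}u)=\E(F_{ik}P_{ik}u)$. Therefore
\[
v=\E(TLu)=\sum_i\E(D_i\,L_iu)+I^{-1}\sum_{i<k}\E(R_{ik}\,P_{ik}u).
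\]
By \eqref{eq:ops}, $\sum_i\E(L_iu)^2\le(1+2/I)v$ and $I^{-1}\sum_{i<k}\E(P_{ik}u)^2=2\E(uLu)\le2v$. Since $I^{-1}\sum_{i<k}R_{ik}^2=\hW/2$, the Cauchy--Schwarz inequality gives
\[
v\le\{(1+2/I)\,v\,\E\hV\}^{1/2}+(v\,\E\hW)^{1/2}.
\]
This is the scalar bound. Apply it to each linear combination of $\bm T$ and use $(x+y)^2\le(1+\kappa)x^2+(1+\kappa^{-1})y^2$ to obtain the vector bound. \hfill$\square$

\emph{Proof of Corollary \ref{cor:arm}.} If $A_i\ne A_k$, the two deletions act on different summands of $\bm T$. Hence $R_{ik}=0$, and we may let $\kappa\to0$.

For equality, take $J=1$ and two arms of size $m=I/2$. Let the clusters have scalar outcomes $x_i$ that do not depend on the adoption time, with $\sum_ix_i=0$ and $\bm x\ne\bm0$. For both arms use the rule
\[
f(S)=\tfrac12\sum_{i\in S}x_i\quad(|S|=m),\qquad f(S)=\frac{m}{I+2}\sum_{i\in S}x_i\quad(|S|=m-1),
\]
and let $T=f\{\calI(1)\}-f\{\calI(\infty)\}=\sum_{i\in\calI(1)}x_i$. Then $\E T=0$ and $v=m^2\|\bm x\|^2/\{I(I-1)\}$. The scores are $D_i=(T\pm mx_i)/(I+2)$, with the plus sign in arm $1$. Thus
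\[
\E\hV=\frac{3Iv+m^2\|\bm x\|^2}{(I+2)^2}=\frac{Iv}{I+2}.\tag*{$\square$}
\]

\subsection*{S2\quad An isoperimetric inequality for complete randomization}

Let $\Gamma(x)=\phi\{\Phi^{-1}(x)\}$, with $\Gamma(0)=\Gamma(1)=0$. This function is concave and symmetric about $1/2$, and $\Gamma''=-1/\Gamma$. On $[\eta,1-\eta]$, concavity gives $\Gamma\ge\eta/2$ and $|\Gamma'|\le\Gamma/\eta$. Hence $|\Gamma'''|=|(1/\Gamma)'|\le2\eta^{-2}$ there.

\begin{lemma}\label{lem:bob}
Let $\sigma=1$, $\eps\le1/2$, $0<\eta\le1/4$ and $m\ge1$. Let $\psi:\mathbb R\to[\eta,1-\eta]$ be twice differentiable, with $|\psi'|\le m$ and $|\psi''|\le m^2$. Then
\[
\Gamma\{\E\psi(T)\}\le\E\,\Gamma\{\psi(T)\}+\E\{|\psi'(T)|\,\se\}+Cm^3\eta^{-2}\eps .
\]
\end{lemma}

\emph{Proof.} We have $\E\,\se\ge1/2$ and $\sum_i|D_i|^3\ge I^{-1/2}\se^3$, so $I^{-1/2}\le8\eps$. For a uniformly random ordered pair $(i,k)$ of distinct clusters, independent of $\omega$,
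\begin{equation}\label{eq:mom}
\E D_i^2\le C/I,\qquad \E|D_i|^3\le\eps/I,\qquad \E R_{ik}^2\le2\eps^2/I .
\end{equation}
Put $g=\psi(T)$, $d_i=\psi'(T)D_i$ and $r_{ik}=1(A_i\ne A_k)\{g-\psi(T_{-ik})-d_i-d_k\}$. As in \eqref{eq:swap}, and by Taylor's theorem,
\begin{equation}\label{eq:swapg}
g-g^{ik}=(d_i+d_k+r_{ik})-(d_i+d_k+r_{ik})^{ik},\qquad |r_{ik}|\le m|R_{ik}|+m^2(D_i^2+D_k^2).
\end{equation}
Let $i_1,\ldots,i_I$ be a uniformly random ordering of the clusters, independent of $\omega$. Let $\calF_s$ be generated by $(i_n,\omega(i_n))$ for $n\le s$, and write $\E_s=\E(\cdot\mid\calF_s)$. Define
\[
N_s=\E_sg,\qquad \Delta_s=N_s-N_{s-1},\qquad X_s=\E_sd_{i_s}.
\]

\emph{Step 1: reduction to one increment.} Let
\[
B_s=\Bigl\{\Gamma(N_s)^2+\sum_{n\le s}(\E_sd_{i_n})^2\Bigr\}^{1/2},\qquad M_s=\E_{s-1}\{\Gamma(N_s)^2+X_s^2\}^{1/2}.
\]
Conditional Jensen's inequality for the Euclidean norm gives
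\[
\E_{s-1}B_s\ge\Bigl\{M_s^2+\sum_{n<s}(\E_{s-1}d_{i_n})^2\Bigr\}^{1/2}\ge B_{s-1}-\{\Gamma(N_{s-1})-M_s\}_+ .
\]
Here $B_0=\Gamma(\E g)$ and $B_I\le\Gamma(g)+|\psi'(T)|\,\se$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{s=1}^I\E\{\Gamma(N_{s-1})-M_s\}_+\le Cm^3\eta^{-2}\eps .
\end{equation}
The term $s=I$ is zero because $\Delta_I=0$. From now on, $s<I$.

\emph{Step 2: expansion.} For $y>0$ we have $(y^2+X^2)^{1/2}\ge y+X^2/(2y)-|X|^3/(2y^2)$. Together with the bounds on $\Gamma$, this gives, for $x$ and $x+\Delta$ in $[\eta,1-\eta]$,
\[
\{\Gamma(x+\Delta)^2+X^2\}^{1/2}\ge\Gamma(x)+\Gamma'(x)\Delta+\frac{X^2-\Delta^2}{2\Gamma(x)}-C\eta^{-2}(|\Delta|^3+|X|^3).
\]
Since $\E_{s-1}\Delta_s=0$,
\begin{equation}\label{eq:step}
\{\Gamma(N_{s-1})-M_s\}_+\le\eta^{-1}\{\E_{s-1}(\Delta_s^2-X_s^2)\}_++C\eta^{-2}\E_{s-1}(|\Delta_s|^3+|X_s|^3).
\end{equation}

\emph{Step 3: comparison of second moments.} Condition on $\calF_{s-1}$. There remain $\nu=I-s+1\ge2$ clusters and as many slots, and $\omega$ is a uniform bijection between them. The pair $(i,k)=(i_s,i_{s+1})$ is uniform among ordered pairs of remaining clusters, and independent of $\omega$. For a remaining cluster $n$ and slot $b$, let
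\[
\Delta(n,b)=\E\{g\mid\calF_{s-1},\omega(n)=b\}-N_{s-1}.
\]
This $\nu\times\nu$ array has zero row sums and zero column sums. We have $\Delta_s=\Delta\{i,\omega(i)\}$. The variable $\Delta_s'=\Delta\{i,\omega(k)\}$ has the same conditional law, because both cells are uniform on the array. Let $v=\E_{s-1}\Delta_s^2$.

Given $\calF_s$, the bijection obtained by exchanging $i$ and $k$ is uniform among the remaining bijections that do not send $i$ to $\omega(i)$. Hence $\E_sg^{ik}=(\nu N_{s-1}-N_s)/(\nu-1)$, that is,
\begin{equation}\label{eq:inc}
\Delta_s=(1-1/\nu)\,\E_s(g-g^{ik}).
\end{equation}
It follows that $v\le\E_{s-1}\{\Delta_s(g-g^{ik})\}$. Substitute \eqref{eq:swapg}, and exchange $\omega(i)$ and $\omega(k)$ in the second resulting term. This gives
\[
v\le\E_{s-1}\{(\Delta_s-\Delta_s')(d_i+d_k+r_{ik})\}.
\]
The leading term is $\E_{s-1}(\Delta_sd_i)=\E_{s-1}(\Delta_sX_s)\le(v+\E_{s-1}X_s^2)/2$. The other three terms that involve $d$ are small, for the following reasons.
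\begin{itemize}
\item Given $\omega$ and $i$, the mean of $\Delta_s'$ is $-\Delta\{i,\omega(i)\}/(\nu-1)$, since row sums vanish.
\item Given $\omega$ and $k$, the mean of $\Delta_s'$ is $-\Delta\{k,\omega(k)\}/(\nu-1)$, since column sums vanish.
\item Given $\omega$ and $k$, the mean of $\Delta_s$ is $[\Sigma-\Delta\{k,\omega(k)\}]/(\nu-1)$, where $\Sigma=\sum_n\Delta\{n,\omega(n)\}$. By the variance formula of Hoeffding (1951), $\E_{s-1}\Sigma^2=\nu^2v/(\nu-1)$.
\end{itemize}
Each of these three conditional means has second moment at most $Cv/\nu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cmp}
\{\E_{s-1}(\Delta_s^2-X_s^2)\}_+\le C\nu^{-1/2}(v\,\E_{s-1}d_i^2)^{1/2}+2\E_{s-1}\{(|\Delta_s|+|\Delta_s'|)|r_{ik}|\}.
\end{equation}

\emph{Step 4: summation.} Unconditionally, $(i,k)$ is a uniform pair independent of $\omega$, so \eqref{eq:mom} applies. We have $|g-g^{ik}|\le\min(1,m|T-T^{ik}|)$ and $\min(1,x+y)^3\le4(x^3+y^2)$ for $x,y\ge0$. Thus \eqref{eq:swap} and \eqref{eq:inc} give
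\[
\E\Delta_s^2\le Cm^2/I,\qquad \E|\Delta_s|^3\le C(m^3\eps+m^2\eps^2)/I\le Cm^3\eps/I .
\]
Also $\E d_i^2\le Cm^2/I$ and $\E|X_s|^3\le m^3\eps/I$. The first term of \eqref{eq:cmp} therefore has expectation at most $Cm^2/(I\nu^{1/2})$. Its sum over $s$ is at most $Cm^2I^{-1/2}\le Cm^2\eps$. By \eqref{eq:swapg} and H\"older's inequality, the second term has expectation at most
\[
Cm(\E\Delta_s^2\,\E R_{ik}^2)^{1/2}+Cm^2(\E|\Delta_s|^3)^{1/3}(\E|D_i|^3)^{2/3}\le Cm^3\eps/I .
\]
Inserting these bounds in \eqref{eq:step} and summing over $s$ proves \eqref{eq:goal}. \hfill$\square$

\subsection*{S3\quad Proofs of Theorems \ref{thm:contr} and \ref{thm:cover}}

By rescaling, take $\sigma=1$. Write $\lambda=\eps^{1/10}$.

\emph{Proof of Theorem \ref{thm:contr}.} Let $h=\eps^{1/9}$ and $\eta=h^2$, with $\eps$ small enough that $\eta\le1/4$. Let $\xi\sim\mathcal N(0,1)$ be independent of $T$. The distribution function of $T+h\xi$ is $H(t)=\E\Phi\{(t-T)/h\}$, which is smooth and has $H'>0$.

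Apply Lemma \ref{lem:bob} with $m=1/h$ to $\psi(x)=\eta+(1-2\eta)\Phi\{(t-x)/h\}$. Since $\E\psi(T)$ is closer to $1/2$ than $H(t)$ is, $\Gamma\{H(t)\}\le\Gamma\{\E\psi(T)\}$. By concavity, $\Gamma$ changes by at most $\Gamma(\eta)$ over an interval of length $\eta$. Hence $\Gamma\{\psi(x)\}\le\phi\{(t-x)/h\}+\Gamma(\eta)$. We obtain
\begin{equation}\label{eq:ode}
[\Gamma\{H(t)\}-H'(t)]_+\le hH'(t)+\E\Bigl[\frac1h\phi\Bigl(\frac{t-T}h\Bigr)|\se-1|\Bigr]+\Gamma(\eta)+Ch^{-7}\eps .
\end{equation}
Note that $\Gamma(x)\le C\min(x,1-x)^{19/20}$. The integral of \eqref{eq:ode} over $|t-\E T|\le1/h$ is therefore at most $h+\eps+Ch^{9/10}+Ch$. By Theorem \ref{thm:var}, $\Var(T+h\xi)\le C$. Chebyshev's inequality then gives $\Gamma\{H(t)\}\le C|t-\E T|^{-19/10}$, so the rest of the line contributes at most $Ch^{9/10}$. Since $h^{9/10}=\lambda$,
\[
\int[\Gamma\{H(t)\}-H'(t)]_+\,dt\le C\lambda .
\]
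Let $q=H^{-1}\circ\Phi$. At $t=q(z)$ we have $q'(z)=\Gamma\{H(t)\}/H'(t)$. This change of variables turns the last bound into
\[
\int\{q'(z)-1\}_+\,\phi(z)\,dz\le C\lambda .
\]
Define $f(z)=q(0)+\int_0^z\min\{q'(y),1\}\,dy$. This function is nondecreasing and $1$-Lipschitz, and $q(z)-f(z)=\int_0^z(q'-1)_+$. Using $\Phi(-|z|)\le C\phi(z)$, we find
\begin{equation}\label{eq:qf}
\E|q(Z)-f(Z)|=\int\{q'(z)-1\}_+\Phi(-|z|)\,dz\le C\lambda,\qquad |q(z)-f(z)|\le\frac{C\lambda}{\phi(z)}.
\end{equation}

It remains to replace $q$ by $Q\circ\Phi$. The quantile coupling minimizes the expected distance between two laws, so $\E|Q\{\Phi(Z)\}-q(Z)|\le h\E|\xi|\le\lambda$. By Markov's inequality for $|\xi|^9$, $\bbP(h|\xi|>\lambda)\le C_1\lambda$ for an absolute constant $C_1$. Therefore
\[
H^{-1}(x-2C_1\lambda)-\lambda\le Q(x)\le H^{-1}(x+C_1\lambda)+\lambda
\]
whenever the arguments lie in $(0,1)$. Take $x=\Phi(z)$ with $|z|\le K$, and let $\eps_K$ be small. The two arguments then equal $\Phi(z_1)$ and $\Phi(z_2)$, where $|z_1-z|$ and $|z_2-z|$ are at most a multiple of $\lambda$ depending only on $K$, and at most one. The second bound in \eqref{eq:qf} and the Lipschitz property of $f$ finish the proof. \hfill$\square$

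\emph{Proof of Theorem \ref{thm:cover}.} Constants may now depend on $c$. Let $b=|\E T-\theta|$. We may assume that $\lambda$, and in part (b) also $b$, is below a small constant, since otherwise the bounds are trivial. By Chebyshev's inequality, $\bbP(\se<1-\lambda)\le\eps^2/\lambda^2\le\lambda$. So we may replace $c\,\se$ by $c(1-\lambda)$ at a cost of $\lambda$. We then represent $T$ as $Q\{\Phi(Z)\}$.

(a) Every median lies between $Q(1/2)$ and the right limit of $Q$ at $1/2$. Theorem \ref{thm:contr} with $K=c$ thus gives $|\mu-f(0)|\le C\lambda$, and $|Q\{\Phi(z)\}-\mu|\le|z|+C\lambda$ for $|z|\le c$. The last bound is at most $c(1-\lambda)$ when $|z|\le c-C'\lambda$. This proves (a).

(b) Let $f_0=f-\E f(Z)$. We claim that, for every $\gamma>0$, $|f_0|\le\gamma$ on some interval $[u-\gamma,u+\gamma]$ with $|u|\le\gamma-s_\gamma$. Note that $s_\gamma<\gamma$.

The set $\{|f_0|\le\gamma\}$ is a nonempty interval with endpoints $z_-\le z_+$, possibly infinite. Its length is at least $2\gamma$, because $f_0$ is $1$-Lipschitz. If $z_-$ is finite, then $f_0(z)\le-\gamma+(z-z_-)_+$ for all $z$. Taking expectations gives $\E(Z-z_-)_+\ge\gamma$, so $z_-\le-s_\gamma$. Symmetrically, $z_+\ge s_\gamma$. Hence the nonempty interval $[z_-+\gamma,z_+-\gamma]$ meets $[-(\gamma-s_\gamma),\gamma-s_\gamma]$, which proves the claim. Since $\bbP(|Z-u|>\gamma)$ increases with $|u|$, it is at most $\alpha(\gamma)$.

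For $\gamma\in[c/2,c]$, these intervals lie in some $[-K,K]$ with $K$ depending only on $c$. Theorem \ref{thm:contr} gives $|\E T-\E f(Z)|\le C\lambda$, and so
\[
|Q\{\Phi(z)\}-\theta|\le\gamma+C\lambda+b\qquad\text{for }|z-u|\le\gamma .
\]
Take $\gamma=c(1-\lambda)-C\lambda-b$. The noncoverage probability is at most $\alpha(\gamma)+\lambda$. Since $\alpha$ is Lipschitz on $[c/2,c]$, (b) follows. \hfill$\square$

\subsection*{S4\quad Proofs of the remaining results}

\emph{Proof of Proposition \ref{prop:sharp}.} Take $J=1$ and two equal arms. Let half of the clusters have outcome $I^{-1/2}$ and half have outcome $-I^{-1/2}$, whatever their adoption time. Let $\zeta_i$ be the outcome of cluster $i$, with its sign reversed if $A_i=\infty$. Then $G=\sum_i\zeta_i$ has bounded variance and converges to $Z$ in distribution, by the normal approximation to the hypergeometric law.

(a) First let $f$ be piecewise linear, with slopes $\pm1$ and finitely many kinks in each bounded set. Put $T=f(G)$, $T_{-ik}=f(G-\zeta_i-\zeta_k)$ and $D_i=f'(G)\zeta_i$, using the right derivative. Then $\se=1$ and $\sum_i|D_i|^3=I^{-1/2}$. Also $\hW\le16$, and $\hW=0$ unless $G$ is within $2I^{-1/2}$ of a kink. Hence $\eps\to0$, $T\to f(Z)$ in distribution and $\E T\to\E f(Z)$. Every $1$-Lipschitz function is a uniform limit of such functions, so a diagonal sequence gives the general case.

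The choice $f(z)=z$ attains $2\Phi(-c)$. For $\gamma>c$, the choice $f(z)=(z+s_\gamma)_+-\gamma$ has mean zero, and
\[
\bbP\{|f(Z)|>c\}\ge\Phi(-s_\gamma)+\Phi(s_\gamma-\gamma-c).
\]
The right side tends to $\alpha(c)$ as $\gamma\downarrow c$.

(b) Put $T=G^2$, $T_{-ik}=(G-\zeta_i-\zeta_k)^2$ and $D_i=2G\zeta_i$. Then $\se=2|G|$, $\hW\le16/I$ and $\sum_i\E|D_i|^3=O(I^{-1/2})$. The noncoverage probability tends to $\bbP(|Z^2-1|>3.92|Z|)\ge\bbP(|Z|<0.24)>0.18$. \hfill$\square$

\emph{Proof of Corollary \ref{cor:ml}.} Let $S=\calI(a)$ and draw $i$ uniformly from $S$. Given $S\setminus i$, the cluster $i$ is uniform over the other $I-|S|+1$ clusters. The bracket in \eqref{eq:mickey} therefore has conditional mean $\sum_k(\widetilde Y_{kj}(a))_{j\le J}$, which proves unbiasedness. The estimator is arm-wise, so Corollary \ref{cor:arm} and Theorem \ref{thm:cover}(b) give the rest. \hfill$\square$

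\emph{Proof of Proposition \ref{prop:prim}.} Take $\sigma=1$. Since $|R_{ik}|\le|D_{ik|\emptyset}|$, we have $\hW\le\|\bm D_\emptyset\|^2\le\delta^2$. Thus $\E\hW\le\rho^2$.

Let $\bm d_S$ be the vector with entries $D_{i|S}$ for $i\notin S$ and zero otherwise, and let $\hV_{-S}=\|\bm d_S\|^2$. Fix $|S|\le1$. The matrix $\bm M=\mathrm{diag}(\bm d_S)+\bm D_S$ is symmetric and has norm at most $2\delta$. For $k\notin S$ we have $\bm d_{S\cup k}=\bm d_S-\bm M_{\cdot k}$, where $\bm M_{\cdot k}$ is the $k$th column. Hence
\[
\hV_{-S}-\hV_{-(S\cup k)}=2(\bm M\bm d_S)_k-\|\bm M_{\cdot k}\|^2 .
\]
Since $\|\bm d_S\|\le\se+2\delta$,
\[
\sum_{k\notin S}\{\hV_{-S}-\hV_{-(S\cup k)}\}^2\le C(\delta^2\hV+I\delta^4).
\]
Using this for $S=\emptyset$ and for each singleton gives $I^{-1}\sum_{i\ne k}(\hV-\hV_{-ik})^2\le C(\delta^2\hV+I\delta^4)$.

Now apply Theorem \ref{thm:var} to the statistic $\hV$, with refits $\hV_{-ik}$ and zero scores. For $v=\Var(\hV)$ this yields
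\[
v\le C\{\rho^2(1+v)^{1/2}+\rho^4\},
\]
so $v\le C\rho^2$. Finally, $\E(\se-1)^2\le v$ and $\sum_i\E|D_i|^3\le\E(\delta\hV)\le\rho(1+v)^{1/2}$. \hfill$\square$

\emph{Proof of Corollary \ref{cor:gls}.} Work with any fit that has at most one cluster deleted, and suppress $S$. By the Woodbury identity, deleting a further set $U$ lowers the estimate by
\[
\bm w_U^\top(\Id-\bm H_{UU})^{-1}\bm e_U,
\]
where the subscript $U$ denotes stacking. This quantity depends on the residuals only through $\bm X_U^\top\bm e_U$, so projecting them does not change it. In particular, $|D_i|\le\chi\bar w\bar e$.

Let $\widetilde{\bm w}_i=(\Id-\bm H_{ii})^{-1}\bm w_i$, and define $\widetilde{\bm e}_i$ likewise. For $U=\{i,k\}$, write $\Id-\bm H_{UU}=\bm\Lambda-\bm O$, where $\bm\Lambda$ is block diagonal and $\bm O$ has zero diagonal blocks. The identity
\[
(\bm\Lambda-\bm O)^{-1}=\bm\Lambda^{-1}+\bm\Lambda^{-1}\bm O\bm\Lambda^{-1}+\bm\Lambda^{-1}\bm O(\bm\Lambda-\bm O)^{-1}\bm O\bm\Lambda^{-1}
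\]
gives
\[
-D_{ik}=\widetilde{\bm w}_i^\top\bm H_{ik}\widetilde{\bm e}_k+\widetilde{\bm w}_k^\top\bm H_{ki}\widetilde{\bm e}_i+t_{ik},\qquad |t_{ik}|\le2\chi^3\bar w\bar e\,\|\bm H_{ik}\|^2 .
\]
Since $\bm0\preceq\bm H\preceq\Id$, the matrix $(\widetilde{\bm w}_i^\top\bm H_{ik}\widetilde{\bm e}_k)_{i,k}$ has norm at most $\chi^2\bar w\bar e$. Removing its diagonal at most doubles this bound. The matrix $(t_{ik})$ is symmetric, and $\sum_k\|\bm H_{ik}\|^2\le\mathrm{tr}(\bm H^2)_{ii}\le\bar h$, so its norm is at most $2\bar h\chi^3\bar w\bar e$. As $\chi\ge1$, the stated $\delta$ bounds both $|D_{i|S}|$ and $\|\bm D_S\|$. Proposition \ref{prop:prim} and Theorem \ref{thm:cover}(b) with $\theta=\E T$ complete the proof. \hfill$\square$

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Athey, S. and Imbens, G. W. (2022). Design-based analysis in difference-in-differences settings with staggered adoption. \emph{J. Econometrics} 226, 62--79.
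\item Barthe, F. and Maurey, B. (2000). Some remarks on isoperimetry of Gaussian type. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36, 419--434.
\item Bloznelis, M. and G\"otze, F. (2001). Orthogonal decomposition of finite population statistics and its applications to distributional asymptotics. \emph{Ann. Statist.} 29, 899--917.
\item Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25, 206--214.
\item Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30, 207--216.
\item Boudou, A.-S., Caputo, P., Dai Pra, P. and Posta, G. (2006). Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 222--258.
\item Capitaine, M., Hsu, E. P. and Ledoux, M. (1997). Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces. \emph{Electron. Commun. Probab.} 2, 71--81.
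\item Chatterjee, S. (2008). A new method of normal approximation. \emph{Ann. Probab.} 36, 1584--1610.
\item Chen, X. and Li, F. (2025). Model-assisted inference for dynamic causal effects in staggered rollout cluster randomized experiments. arXiv:2502.10939.
\item Diaconis, P. and Shahshahani, M. (1981). Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 159--179.
\item Efron, B. and Stein, C. (1981). The jackknife estimate of variance. \emph{Ann. Statist.} 9, 586--596.
\item Guo, K. and Basse, G. (2023). The generalized Oaxaca--Blinder estimator. \emph{J. Amer. Statist. Assoc.} 118, 524--536.
\item Hansen, B. E. (2022). Jackknife standard errors for clustered regression. Working paper, University of Wisconsin.
\item Hoeffding, W. (1951). A combinatorial central limit theorem. \emph{Ann. Math. Statist.} 22, 558--566.
\item Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. \emph{J. R. Stat. Soc. B} 86, 586--622.
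\item Lei, L. and Ding, P. (2021). Regression adjustment in completely randomized experiments with a diverging number of covariates. \emph{Biometrika} 108, 815--828.
\item Li, X. and Ding, P. (2017). General forms of finite population central limit theorems with applications to causal inference. \emph{J. Amer. Statist. Assoc.} 112, 1759--1769.
\item Liang, K.-Y. and Zeger, S. L. (1986). Longitudinal data analysis using generalized linear models. \emph{Biometrika} 73, 13--22.
\item Lin, W. (2013). Agnostic notes on regression adjustments to experimental data. \emph{Ann. Appl. Stat.} 7, 295--318.
\item Lu, X., Yang, F. and Wang, Y. (2023). Debiased regression adjustment in completely randomized experiments with moderately high-dimensional covariates. arXiv:2309.02073.
\item Mancl, L. A. and DeRouen, T. A. (2001). A covariance estimator for GEE with improved small-sample properties. \emph{Biometrics} 57, 126--134.
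\item Mickey, M. R. (1959). Some finite population unbiased ratio and regression estimators. \emph{J. Amer. Statist. Assoc.} 54, 594--612.
\item Neyman, J. (1923). On the application of probability theory to agricultural experiments. Translated in \emph{Statist. Sci.} 5 (1990), 465--472.
\item Ouyang, Y., Taljaard, M., Hughes, J. P. and Li, F. (2026). Which small-sample correction should be used when analyzing stepped-wedge designs with time-varying treatment effects? arXiv:2604.18323.
\item Park, B. and Wager, S. (2026). Neyman jackknife: design-based variance estimation for causal inference under interference. arXiv:2604.24017.
\item Roth, J. and Sant'Anna, P. H. C. (2023). Efficient estimation for staggered rollout designs. \emph{J. Polit. Econ. Microecon.} 1, 669--709.
\item Sanguiao Sande, L. and Zhang, L.-C. (2021). Design-unbiased statistical learning in survey sampling. \emph{Sankhy\=a A} 83, 714--744.
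\item Shi, L. and Ding, P. (2022). Berry--Esseen bounds for design-based causal inference with possibly diverging treatment levels and varying group sizes. arXiv preprint.
\item Su, F. and Ding, P. (2021). Model-assisted analyses of cluster-randomized experiments. \emph{J. R. Stat. Soc. B} 83, 994--1015.
\item Sudakov, V. N. and Tsirelson, B. S. (1974). Extremal properties of half-spaces for spherically invariant measures. \emph{Zap. Nauchn. Sem. LOMI} 41, 14--24.
\item Wu, E. and Gagnon-Bartsch, J. A. (2018). The LOOP estimator: adjusting for covariates in randomized experiments. \emph{Eval. Rev.} 42, 458--488.
\end{list}}

\end{document}
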